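\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\setlist[enumerate]{label=\textnormal{(\roman*)},leftmargin=*,itemsep=3pt,topsep=5pt}

\title[Entire solutions of $\det D^2u=u^q$]
{Entire solutions of the Monge--Amp\`ere equation $\det D^2u=u^q$ with bounded zero set have ellipsoidal level sets}
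\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq2$ and $-n<q<n$. We show that a nonnegative convex solution of $\det D^2u=u^q$ in $\R^n$ is radial up to an affine map, provided its zero set is bounded (and empty if $q\leq0$). This extends the J\"orgens--Calabi--Pogorelov theorem and settles the case of bounded coincidence sets in the classification of entire solutions of the Monge--Amp\`ere obstacle problem. The main tool is a pointwise inequality for a parallel chord movement of the level sets. It also solves the affine invariant overdetermined problem for $\det D^2u=f(u)$ with an arbitrary smooth positive $f$.
\end{abstract}
\maketitle

\section{Introduction and statement of the main result}\label{sec:intro}

This paper classifies the nonnegative convex solutions of
\begin{equation}\label{eq:main}
 \det D^2u=u^q\quad\text{in }\R^n,\qquad n\geq2,\quad -n<q<n,
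\end{equation}
whose zero set is bounded. We show that their level sets are concentric homothetic ellipsoids.

\medskip
For $q=0$, every entire convex solution is a quadratic polynomial. This is due to J\"orgens \cite{Jorgens} for $n=2$, to Calabi \cite{Calabi58} for $n\leq5$, and to Pogorelov \cite{Pogorelov} in all dimensions. Caffarelli and Li \cite{CL} extended the theorem to right-hand sides that equal $1$ outside a compact set.

\medskip
For $0<q<n$, a solution may vanish on an open set, and \eqref{eq:main} is the global form of the Monge--Amp\`ere obstacle problem
\[
 \det D^2u=u^q\chi_{\{u>0\}},\qquad u\geq0.
\]
The case $q=0$ of this problem was studied by Savin \cite{Savin} and by Huang--Tang--Wang \cite{HTW}. In that case, entire solutions with a bounded coincidence set $\{u=0\}$ correspond under the Legendre transform to solutions of $\det D^2v=1$ with an isolated singularity. These were classified by Jin and Xiong \cite{JX}.

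\medskip
Jin--Tu--Xiong \cite{JTX} developed the free boundary theory for the whole range $0\leq q<n$, which arises from the $L_p$ Minkowski problem. They obtained a Liouville theorem for entire solutions whose coincidence set is unbounded. To our knowledge, the bounded case has remained open for $0<q<n$, and so has the classification of positive solutions for $0<|q|<n$. We settle both.

\medskip
We call a convex function \emph{ellipsoidal} if it becomes radial after an affine change of variables that preserves volume. Solutions are understood in the sense of Aleksandrov.

\begin{theorem}[Entire solutions with bounded zero set are ellipsoidal]\label{thm:main}
Let $n\geq2$ and $-n<q<n$, and let $u:\R^n\to[0,\infty)$ be a convex solution of \eqref{eq:main}. If $q>0$, assume that $\{u=0\}$ is bounded, possibly empty. If $q\leq0$, assume that $u>0$. Then $u$ is ellipsoidal. In particular, $\{u=0\}$ is empty, a point, or a closed ellipsoid.
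\end{theorem}

No condition is imposed at infinity. Some lower bound on $q$ is necessary: for $q=-(n+2)$, Klartag \cite{Klartag} constructed positive entire solutions whose gradient image is an arbitrary centered convex body. We do not treat the borderline exponents $q=\pm n$.

\medskip
Two other lines of work are close to ours. For the classical obstacle problem, bounded coincidence sets of global solutions have long been known to be ellipsoids, and the classification was completed by Eberle--Figalli--Weiss \cite{EFW}. On bounded domains, Brandolini--Gavitone--Nitsch--Trombetti \cite{BGNT} proved an affine invariant analogue of Serrin's theorem \cite{Serrin} for the equation $\det D^2u=1$. Theorem \ref{thm:serrin} below extends their result to $\det D^2u=f(u)$ for every smooth positive $f$. This includes the Monge--Amp\`ere eigenvalue problem.

\medskip
Our starting point is the proof by Gu \cite{Gu} that triangles minimize the planar Monge--Amp\`ere eigenvalue. Gu transports a solution along a parallel chord movement, in the sense of \cite{RS,CG}, and controls the change of its Monge--Amp\`ere energy. We transport the solution in the same way, but we let the speed depend on the level: each chord of each level set moves with speed given by the height of its midpoint. For this movement, the planar energy estimate is replaced by a pointwise inequality that holds in all dimensions and for every right-hand side $f(u)$.

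\medskip
The argument has four parts.
\begin{enumerate}
\item Write $z=(x,y)\in\R^{n-1}\times\R$, and let $\eta(z)$ be the height of the midpoint of the vertical chord of the level set through $z$. Then $\eta$ satisfies a second order differential inequality, and equality forces $\eta$ to be affine. See Lemma \ref{lem:chord}.
\item The inequality has two consequences. The derivative of the energy of $\{u<s\}$ along the movement is convex in $s$, and $\eta$ obeys a maximum principle. See Propositions \ref{prop:convex} and \ref{prop:max}.
\item A monotonicity formula shows that the limits of $u$ at infinity are homogeneous. For a homogeneous solution the derivative in (ii) vanishes, so these limits are ellipsoidal. See Proposition \ref{prop:limit}.
\item At large scales, the relative distance from $\eta$ to the affine functions at least doubles when the level is multiplied by a fixed factor. By (iii) this distance tends to zero, so it vanishes. See Proposition \ref{prop:decay}.
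\end{enumerate}

Several ideas here come from elsewhere. Brock \cite{Brock} derived symmetry of solutions by differentiating along continuous Steiner symmetrization, and the same principle gives rigidity theorems for convex bodies in \cite{MSY,LX}. The maximum principle for $\eta$ is a counterpart of the moving plane method \cite{Serrin,GNN}. The monotonicity formula is of the type introduced by Weiss \cite{Weiss}; Collins and Tong \cite{CT} found a different one for optimal transport. For homogeneous solutions, the conclusion of (iii) is equivalent to the classical fact that closed affine spheres are ellipsoids; see \cite{Calabi72}. Part (iv) follows the compactness method of Avellaneda and Lin \cite{AL}.

\medskip
We write $|E|$ for Lebesgue measure, $B_r$ for the ball of radius $r$ about the origin, and $\mu_v(E)=|\partial v(E)|$ for the Monge--Amp\`ere measure of a convex function $v$. Thus \eqref{eq:main} means $\mu_u=u^q\dd z$. We use John's lemma and the following standard facts; see \cite{Figalli}. The last two are due to Caffarelli \cite{Caf1,Caf2}.
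\begin{enumerate}[label=\textnormal{(F\arabic*)}]
\item If $v,w$ are convex on $\R^n$, $O$ is bounded and open, $v\geq w$ in $O$, and $v=w$ on $\partial O$, then $\mu_v(O)\leq\mu_w(O)$.
\item If $\Omega$ is a bounded convex domain and $v\in C(\overline\Omega)$ is convex and zero on $\partial\Omega$, then
$|v(z)|^n\leq C_n(\diam\Omega)^{n-1}\dist(z,\partial\Omega)\,\mu_v(\Omega)$.
\item Monge--Amp\`ere measures converge weakly under locally uniform convergence of convex functions.
\item Let $\ell$ be a supporting affine function of $v$ such that $\{v=\ell\}$ has more than one point. Then $\{v=\ell\}$ has no extreme point near which $\mu_v$ has a density bounded between two positive constants.
\item A strictly convex solution of $\det D^2v=g$, with $g$ positive and H\"older continuous, is locally $C^{2,\alpha}$. The estimate is uniform along a sequence of solutions that converges locally uniformly to a strictly convex function, if the right-hand sides have uniform positive lower bounds and uniform H\"older norms. For $g=v^q$ with $v>0$, Schauder theory then gives estimates of all orders.
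\end{enumerate}

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{sec:chords} treats the midpoint function for a general right-hand side $f(u)$. Section \ref{sec:proof} contains the proof of Theorem \ref{thm:main} and ends with the overdetermined problem.

\section{Parallel chords, their midpoints, and level sets}\label{sec:chords}

In this section, $u$ is a convex function on an open convex subset of $\R^n$, it attains its minimum $m$, and $M\in(m,\infty]$. We assume that
\[
 \Omega_s=\{u<s\}
\]
has compact closure in the domain of $u$ for $m<s<M$. We also assume that $u$ is smooth in the connected open set $A=\{m<u<M\}$ and satisfies
\[
 \det D^2u=f(u)\quad\text{in }A,
\]
where $f$ is smooth and positive on $(m,M)$. Then $Du\neq0$ and $D^2u>0$ in $A$.

Let $U=(U^{ij})$ be the cofactor matrix of $D^2u$. Its rows are divergence free, and $U^{ij}u_{jk}=f(u)\delta_{ik}$; repeated indices are summed. Set
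\begin{equation}\label{eq:P}
 P=U^{ij}u_iu_j=\kappa\,|Du|^{n+1},
\end{equation}
where $\kappa$ is the Gauss curvature of the level set. The function $P$ is invariant under affine maps that preserve volume. We denote the outer unit normal of $\Omega_s$ by $\nu$.

\subsection{A pointwise inequality for the midpoint function}

Fix a direction, and choose orthonormal coordinates $z=(x,y)$ in which it is vertical. For $z\in A$, the vertical line through $z$ meets $\overline{\Omega}_{u(z)}$ in a segment with one endpoint at $z$. Denote the other endpoint by
\[
 \sigma(z)=(x,\,2\eta(z)-y),
\]
with $\sigma(z)=z$ if the segment is a point. We call $\eta$ the \emph{midpoint function}. By definition,
\[
 u\circ\sigma=u,\qquad\eta\circ\sigma=\eta.
\]
The maps $(x,y)\mapsto(x,y-t\eta(x,y))$, $0\leq t\leq2$, define a parallel chord movement of all the level sets at once.

\begin{lemma}[Chord inequality]\label{lem:chord}
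The function $\eta$ is smooth in $A$, and
\begin{equation}\label{eq:chord}
 \cD:=u_y\,U^{ij}\eta_{ij}+2f(u)\,\eta_y\geq0.
\end{equation}
If $\cD\equiv0$, then $\eta$ is an affine function of $x$.
\end{lemma}

\begin{proof}
Where $u_y\neq0$, the map $\sigma$ is smooth by the implicit function theorem. Near a point where $u_y=0$, we have $u_{yy}>0$. The Morse lemma with parameters gives $u=g(x)+\zeta(x,y)^2$, with $g,\zeta$ smooth and $\zeta_y>0$. In the coordinates $(x,\zeta)$, the map $\sigma$ changes the sign of $\zeta$. Hence $\sigma$ is smooth in $A$, and in both cases
\[
 \rho:=1-2\eta_y=-\det D\sigma>0.
\]

Differentiating $u=u\circ\sigma$ in $y$ gives $u_y=-\rho\,(u_y\circ\sigma)$. Differentiating it twice gives
\[
 D^2u=N+2(u_y\circ\sigma)D^2\eta,\qquad N:=(D\sigma)^T\,(D^2u\circ\sigma)\,D\sigma.
\]
Therefore
\begin{equation}\label{eq:hessians}
 2u_yD^2\eta=\rho\,(N-D^2u).
\end{equation}
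The matrix $N$ is positive definite. Since $u\circ\sigma=u$, the equation gives $\det N=\rho^2f(u)$. Contracting \eqref{eq:hessians} with $U$ and applying the arithmetic--geometric mean inequality twice, we obtain
\[
 \frac{2\cD}{f(u)}=\rho\tr\bigl((D^2u)^{-1}N\bigr)-(n+2)\rho+2
 \geq n\rho^{1+2/n}-(n+2)\rho+2\geq0.
\]

If $\cD\equiv0$, then both inequalities are equalities. Thus $\rho=1$ and $N=D^2u$, so $\eta_y=0$ and $u_yD^2\eta=0$. The set $\{u_y\neq0\}$ is dense in $A$, and $A$ is connected. Hence $\eta$ is an affine function of $x$.
\end{proof}

The next lemma is the usual way of recognizing ellipsoids from the midpoints of their chords.

\begin{lemma}\label{lem:ellipsoid}
If the midpoint function in every direction is affine, then $u$ is ellipsoidal on $\{u<M\}$.
\end{lemma}

\begin{proof}
For each direction $e$, the map $\sigma$ extends to an affine reflection $R_e$ in the direction $e$ that preserves every $\Omega_s$. Fix $s_1\in(m,M)$. After an affine change of variables that preserves volume, $\Omega_{s_1}$ has centroid $0$ and scalar inertia matrix. Every affine map preserving $\Omega_{s_1}$ is then orthogonal. So $R_e$ is the orthogonal reflection in $e^\perp$. These reflections generate the orthogonal group, and hence every $\Omega_s$ is a ball about the origin.
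\end{proof}

\subsection{The derivative of the energy and a maximum principle}

The function $\eta$ takes the same value at the two ends of each vertical chord of $\Omega_s$. Consequently,
\begin{equation}\label{eq:volume}
 \int_{\partial\Omega_s}\eta\,\nu_y\dd S=0.
\end{equation}
Define
\begin{equation}\label{eq:J}
 J(s)=\int_{\partial\Omega_s}\eta\,P\,\nu_y\dd S,\qquad \Pi(s)=\int_{\partial\Omega_s}P\dd S.
\end{equation}
When $u$ is smooth and uniformly convex near its minimum, $J(s)$ is the derivative at $t=0$ of the Monge--Amp\`ere energy $\int_{\Omega_s}(s-u)\dd\mu_u$ along the chord movement. We will only use the definition \eqref{eq:J}.

\begin{proposition}\label{prop:convex}
The function $J$ is convex on $(m,M)$. If $J\equiv0$, then $\eta$ is an affine function of $x$.
\end{proposition}

\begin{proof}
Let $v=\eta u_y$. Differentiating the equation gives $U^{ij}u_{yij}=f'(u)u_y$, and so
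\[
 U^{ij}v_{ij}=\cD+f'(u)v.
\]
By the coarea formula and \eqref{eq:volume}, $\int_Ag(u)v\dd z=0$ for every $g\in C_c((m,M))$. For $\psi\in C_c^\infty((m,M))$, two integrations by parts therefore give
\[
 \int_A\psi(u)\cD\dd z
 =\int_A\psi(u)U^{ij}v_{ij}\dd z
 =\int_Av\bigl(\psi''(u)P+n\psi'(u)f(u)\bigr)\dd z
 =\int_m^M\psi''J\dd s.
\]
Since $\cD\geq0$, the smooth function $J$ is convex. If $J\equiv0$, then $\cD\equiv0$, and Lemma \ref{lem:chord} applies.
\end{proof}

The following maximum principle needs no monotonicity of $f$, and it allows $\{u=m\}$ to have interior points.

\begin{proposition}\label{prop:max}
Assume that
\begin{equation}\label{eq:small}
 \Pi(s)=o(s-m)\quad\text{as }s\downarrow m.
\end{equation}
Then, for $m<s<M$ and every affine function $\ell$ of $x$,
\[
 \min_{\partial\Omega_s}(\eta-\ell)\leq\eta-\ell\leq\max_{\partial\Omega_s}(\eta-\ell)\quad\text{in }\{m<u\leq s\}.
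\]
\end{proposition}

\begin{proof}
It suffices to prove the upper bound, since we can apply it to $u(x,-y)$. Let $\phi=\eta-\ell$. Changing $\ell$ by a constant, we may assume that $\max_{\partial\Omega_s}\phi=0$. By \eqref{eq:chord},
\[
 \dv\bigl(u_y^2\,UD\phi\bigr)=u_y\cD\geq0\quad\text{where }u_y>0.
\]
For small $\delta>0$, let $\chi$ be the continuous function that is $0$ below $m+\delta$, is $1$ above $m+2\delta$, and is affine in between. The vector field $(u_y)_+^2\,\chi(u)^2\phi_+\,UD\phi$ is Lipschitz in $\overline\Omega_s$ and vanishes on $\partial\Omega_s$. We integrate its divergence and use the Cauchy--Schwarz inequality for the positive definite matrix $U$. This gives
\[
 \int_{\Omega_s}\chi(u)^2(u_y)_+^2\,UD\phi_+\cdot D\phi_+\dd z
 \leq4\int_{\Omega_s}\chi'(u)^2\phi_+^2u_y^2P\dd z
 \leq\frac{C}{\delta^2}\int_{m+\delta}^{m+2\delta}\Pi(t)\dd t.
\]
In the last step we used the coarea formula and the boundedness of $\phi$ and $Du$.

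By \eqref{eq:small}, the right-hand side tends to zero with $\delta$. Hence $D\phi_+=0$ almost everywhere in $\{m<u<s,\ u_y>0\}$. Every point of this set is joined to $\partial\Omega_s$ by a vertical segment inside the set, so $\phi\leq0$ there. Since $\phi\circ\sigma=\phi$, the same bound holds where $u_y<0$. It holds where $u_y=0$ by continuity.
\end{proof}

\subsection{The equation in terms of support functions}

For $\theta\in\Sph$, let $z(s,\theta)$ be the point of $\partial\Omega_s$ with normal $\theta$. Let $h(s,\theta)$ be the support function of $\Omega_s$. Let $G(s,\theta)$ and $F(s,\theta)$ be the values of $|Du|$ and $1/\kappa$ at $z(s,\theta)$. Then $\dd S=F\dd\theta$ and $P=G^{n+1}/F$. Put
\[
 V(s)=|\Omega_s|,\qquad W(s)=\frac1n\int_{\Sph}G^n\dd\theta,\qquad Q(s)=\int_{\Sph}hG^{n+1}\dd\theta.
\]

\begin{lemma}\label{lem:support}
For $m<s<M$,
\begin{equation}\label{eq:support}
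 \partial_sh=\frac1G,\qquad \partial_s(G^{n+1})=(n+1)fF.
\end{equation}
Moreover,
\begin{equation}\label{eq:odes}
 W'=fV',\qquad Q'=nW+n(n+1)fV,\qquad \Pi'=(n+1)f\int_{\partial\Omega_s}\dd S,
\end{equation}
and $W(s)\leq\mu_u(\Omega_s)$.
\end{lemma}

\begin{proof}
Differentiating $u(z(s,\theta))=s$ and $h=\theta\cdot z$ in $s$ gives $\partial_sh=1/G$. Thus $(s,\theta)\mapsto z(s,\theta)$ has Jacobian $F/G$. Its composition with $Du$ is $(s,\theta)\mapsto G\theta$, which has Jacobian $G^{n-1}\partial_sG$; here $\partial_sG\geq0$ because $h$ is concave in $s$. Hence $G^{n-1}\partial_sG=fF/G$, which proves \eqref{eq:support}. The identities \eqref{eq:odes} follow, since
\[
 nV=\int_{\Sph}hF\dd\theta,\qquad V'=\int_{\Sph}\frac FG\dd\theta,\qquad \Pi=\int_{\Sph}G^{n+1}\dd\theta.
\]

Finally, let $0\leq r<G(s,\theta)$. Suppose that $u(z)-r\theta\cdot z$ attains its minimum over $\overline\Omega_s$ at a boundary point. At that point $r\theta=(|Du|+\lambda)\nu$ for some $\lambda\geq0$. Then $\nu=\theta$ and $r\geq G(s,\theta)$, a contradiction. So the minimum is interior, and $r\theta\in\partial u(\Omega_s)$. The set of all such points $r\theta$ has volume $W(s)$.
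\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $u$ be as in Theorem \ref{thm:main}, and let $Z=\{u=0\}$. Set
\[
 p=\frac{n-q}2\in(0,n),\qquad \gamma=\frac np>1.
\]
Equation \eqref{eq:main} is invariant under translations and under the rescalings
\begin{equation}\label{eq:rescale}
 u\mapsto s^{-1}u\bigl(s^{1/\gamma}Tz\bigr),\qquad s>0,\quad T\text{ linear},\quad|\det T|=1.
\end{equation}
It has the homogeneous solution
\[
 u_0(z)=c_0|z|^\gamma,\qquad c_0^{\,n-q}\gamma^n(\gamma-1)=1,
\]
away from the origin. In this section, $c$ and $C$ denote positive constants depending only on $n$ and $q$, unless stated otherwise.

\subsection{Size of the sublevel sets and regularity}

We first check that Section \ref{sec:chords} applies to $u$, with $M=\infty$ and $f(s)=s^q$.

\begin{lemma}\label{lem:size}
Every set $\Omega_s=\{u<s\}$ is bounded, so $u$ attains its minimum $m$. For all sufficiently large $s$,
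\begin{equation}\label{eq:size}
 |\Omega_s|\leq Cs^p,\qquad\mu_u(\Omega_s)\leq Cs^{p+q}.
\end{equation}
Moreover, $u$ is smooth in $\{u>0\}$, and \eqref{eq:small} holds.
\end{lemma}

\begin{proof}
We begin with an elementary bound. If $v$ is convex, $0\leq v\leq s$ on an ellipsoid $E$, and $\mu_v\geq\lambda\dd z$ on $E$, then
\begin{equation}\label{eq:elementary}
 \lambda|E|^2\leq Cs^n.
\end{equation}
Indeed, we may assume that $E=B_R$, and then $\partial v(B_{R/2})\subset\overline B_{2s/R}$.

\medskip
\emph{Step 1. Volume bounds.}
Suppose that $q\leq0$. Then $\mu_u\geq s^q\dd z$ in $\Omega_s$. By \eqref{eq:elementary} and John's lemma, $|\Omega_s|\leq Cs^p$ for every $s>0$. Since $p+q>0$,
\[
 \mu_u(\Omega_s)\leq\sum_{j\geq0}(2^{-j-1}s)^q\,|\Omega_{2^{-j}s}|\leq Cs^{p+q}.
\]

Suppose next that $q>0$. Let $E\subset\Omega_s$ be an ellipsoid; we may again assume that $E=B_R$. Fix an integer $k\geq3$ with $k(n-q)\geq n+1$, and set
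\[
 \psi=s\,t_+^k,\qquad t=\frac{2|z|}R-1.
\]
The function $\psi$ is convex and $C^2$. In $B_R$ it satisfies
\[
 \det D^2\psi\leq Cs^nR^{-2n}t_+^{kn-n-1}\leq Cs^{n-q}R^{-2n}\psi^q.
\]
If $R^{2n}\geq Cs^{n-q}$, then $\det D^2\psi\leq\psi^q$ in $B_R$, while $u\leq\psi$ on $\partial B_R$. For $O=B_R\cap\{u>\psi\}$, (F1) gives $\int_Ou^q\leq\int_O\psi^q$. So $O$ is empty, and $B_{R/2}\subset Z$. It follows that $|E|\leq\max\{Cs^p,2^n|Z|\}$. John's lemma now gives $|\Omega_s|\leq C\max\{s^p,|Z|\}$, and clearly $\mu_u(\Omega_s)\leq s^q|\Omega_s|$.

This proves \eqref{eq:size} in both cases. An open convex set of finite volume is bounded, so every $\Omega_s$ is bounded.

\medskip
\emph{Step 2. Strict convexity.}
Let $\ell$ support $u$ at a point $z_0$ with $u(z_0)>0$. Suppose that $\Sigma=\{u=\ell\}$ has more than one point. Since the sublevel sets are bounded and $u\geq0$, the set $\Sigma$ contains no line. Thus $\Sigma$ is the sum of the convex hull of its extreme points and its recession cone \cite[Theorem 18.5]{Rockafellar}. By (F4), all its extreme points lie in $Z$.

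If $Z$ is empty, this is a contradiction. Otherwise $q>0$, and $z_0=z_1+e$, where $z_1\in Z\cap\Sigma$ and $e$ is a recession direction of $\Sigma$. Then $\ell$ increases strictly along $e$. The convex function $u-\ell\geq0$ vanishes on a ray of direction $e$, so it is nonincreasing along $e$ everywhere. In particular, it is bounded on the half-cylinder $z_0+B_1+[0,\infty)e$. Far out in this half-cylinder we have $u\geq\ell\geq1$, and so $\mu_{u-\ell}\geq\dd z$. This contradicts \eqref{eq:elementary}.

Hence $u$ is strictly convex in $\{u>0\}$, and it is smooth there by (F5).

\medskip
\emph{Step 3. Behavior near the minimum.}
If $m>0$, then $u$ is smooth with $D^2u>0$ near its unique minimum point. Thus $P\leq C'(u-m)$ there for some constant $C'$, and the area of $\partial\Omega_s$ tends to zero as $s\downarrow m$. This gives \eqref{eq:small}.

If $m=0$, then $q>0$. By Lemma \ref{lem:support},
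\[
 \Pi(s)\leq nW(s)\max_{\partial\Omega_s}|Du|\leq ns^q|\Omega_s|\max_{\partial\Omega_s}|Du|\to0\quad\text{as }s\downarrow0.
\]
The last identity in \eqref{eq:odes} then gives $\Pi(s)=O(s^{q+1})$, and \eqref{eq:small} follows.
\end{proof}

\subsection{The limits at infinity}

From now on we assume, after a translation, that $u(0)=m$.

\begin{proposition}\label{prop:limit}
Every sequence tending to infinity has a subsequence $s_k$ with the following property. There are linear maps $T_k$ with $|\det T_k|=1$ such that
\[
 u_k(z)=s_k^{-1}u\bigl(s_k^{1/\gamma}T_kz\bigr)
\]
converges to $u_0$, locally uniformly in $\R^n$ and smoothly on compact subsets of $\R^n\setminus\{0\}$.
\end{proposition}

\begin{proof}
\emph{Step 1. A monotonicity formula.}
For $s>m$, set
\[
 \xi=\frac{hG}{\gamma s}=\frac{z\cdot Du}{\gamma u}>0,\qquad
 \Lambda(s)=s^{p-1}\int_{\Sph}(\xi^{n+1}-1)(1-\xi^{-1})\,h^{-n}\dd\theta\geq0.
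\]
Let $V^\circ=\frac1n\int_{\Sph}h^{-n}\dd\theta$ be the volume of the polar body of $\Omega_s$, and let $\beta=n+1-p>0$. We expand the product in $\Lambda$ and use $\partial_sh=1/G$ and $\gamma p=n$. The result is
\[
 \Lambda=\gamma^{-n-1}s^{-\beta-1}(Q-n\gamma sW)-\gamma\,(s^pV^\circ)'.
\]
Put $H=(n+1)\gamma(sW-s^{q+1}V)-Q$. By \eqref{eq:odes},
\begin{align*}
 sH'-\beta H
 &=\beta Q+\bigl[(n+1)\gamma(1-\beta)-n\bigr]sW
   +(n+1)\bigl[\gamma(\beta-q-1)-n\bigr]s^{q+1}V\\
 &=\beta\,(Q-n\gamma sW),
\end{align*}
because $1-\beta=p-n$ and $\beta-q-1=p$. Therefore
\begin{equation}\label{eq:weiss}
 \Lambda=\Phi',\qquad\text{where}\quad\Phi=\frac{s^{-\beta}H}{\beta\gamma^{n+1}}-\gamma s^pV^\circ.
\end{equation}
By Lemma \ref{lem:support} and \eqref{eq:size}, $\Phi\leq Cs^{1-\beta}W\leq Cs^{2p+q-n}=C$ for large $s$. Hence
\begin{equation}\label{eq:finite}
 \int_{m+1}^\infty\Lambda\dd s<\infty.
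\end{equation}

The measure $h^{-n}\dd s\dd\theta$ equals $P\,(z\cdot Du)^{-n}\dd z$, so $\Lambda$ is unchanged by linear maps that preserve volume. Let $\Lambda_k$ be the corresponding function for a rescaling $u_k$ of the form \eqref{eq:rescale} with $s=s_k\to\infty$. A change of variables and \eqref{eq:finite} give
\begin{equation}\label{eq:vanish}
 \int_{t_1}^{t_2}\Lambda_k\dd t=\int_{s_kt_1}^{s_kt_2}\Lambda\dd s\to0\qquad\text{for }0<t_1<t_2.
\end{equation}

\medskip
\emph{Step 2. The limits are homogeneous.}
Choose $T_k$ so that the John ellipsoid of $\{u_k<1\}$ is a ball. By \eqref{eq:size}, the diameter of this set and its $\mu_{u_k}$-measure are at most $C$. Since $u_k(0)=m/s_k\to0$, (F2) applied to $u_k-1$ gives
\[
 B_c\subset\{u_k<1\}\subset B_C.
\]
By convexity, for fixed $t>0$ and large $k$,
\begin{equation}\label{eq:trapped}
 \tfrac12\min\{t,1\}B_c\subset\{u_k<t\}\subset2\max\{t,1\}B_C.
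\end{equation}
After passing to a subsequence, $\{u_k\leq1\}$ converges in the Hausdorff distance to a convex body $K$ with $0$ in its interior.

Let $h_k(t,\theta)$ be the support function of $\{u_k<t\}$, and let $\zeta_k=\gamma t\,\partial_t\log h_k$. This is the function $1/\xi$ for $u_k$. We have
\[
 (\xi^{n+1}-1)(1-\xi^{-1})\geq(\xi-1)(1-\xi^{-1})=\frac{(1-\zeta)^2}\zeta,\qquad\zeta=\frac1\xi.
\]
By \eqref{eq:vanish} and \eqref{eq:trapped}, the integral of $(1-\zeta_k)^2/\zeta_k$ over $[t_1,t_2]\times\Sph$ with respect to $t^{-1}\dd t\dd\theta$ tends to zero. The integral of $\zeta_k$ stays bounded by \eqref{eq:trapped}. By the Cauchy--Schwarz inequality, the integral of $|1-\zeta_k|$ tends to zero. Hence, for every $t>0$,
\[
 \int_{\Sph}\Bigl|\log\frac{h_k(t,\theta)}{h_k(1,\theta)}-\frac{\log t}\gamma\Bigr|\dd\theta\to0.
\]
The functions $h_k(t,\cdot)$ are uniformly Lipschitz, so $\{u_k\leq t\}$ converges to $t^{1/\gamma}K$. Thus $u_k$ converges locally uniformly to
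\[
 u_\infty(z)=\|z\|_K^\gamma,
\]
where $\|\cdot\|_K$ is the gauge of $K$.

\medskip
\emph{Step 3. The limits are ellipsoidal.}
By (F3), $u_\infty$ solves \eqref{eq:main} in $\R^n\setminus\{0\}$. Since $\gamma>1$, the contact set of each supporting affine function of $u_\infty$ is compact. If such a set had more than one point, it would have an extreme point other than $0$, contrary to (F4). So $u_\infty$ is strictly convex. By (F5), it is smooth away from the origin, and the convergence is smooth there.

We now apply Section \ref{sec:chords} to $u_\infty$. By homogeneity, $G(s,\theta)=s^{1-1/\gamma}G(1,\theta)$. Then \eqref{eq:support} gives
\[
 P=\frac{G^{n+1}}F=\frac\gamma{\gamma-1}\,s^{q+1}.
\]
Thus $P$ is constant on each level set. By \eqref{eq:volume}, $J\equiv0$ in every direction. Proposition \ref{prop:convex} and Lemma \ref{lem:ellipsoid} show that $u_\infty$ is ellipsoidal, with center $0$. After composing the maps $T_k$ with a fixed linear map that preserves volume, $u_\infty$ is radial. The equation then forces $u_\infty=u_0$.
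\end{proof}

\subsection{Flatness of the midpoint surfaces}

We return to $u$ and fix a direction, which we take to be vertical. For $s>m$, define
\[
 a(s)=\min_\ell\ \max_{\partial\Omega_s}|\eta-\ell|,\qquad \varepsilon(s)=\frac{a(s)}{\omega(s)}.
\]
Here $\ell$ ranges over the affine functions of $x$, and $\omega(s)$ is the length of the vertical chord of $\Omega_s$ through the origin. By Proposition \ref{prop:max}, the maximum may also be taken over $\{m<u\leq s\}$. In particular, $a$ is nondecreasing. The ratio $\varepsilon$ is unchanged by linear changes of variables, if the direction is transformed as well.

\begin{proposition}\label{prop:decay}
We have $\varepsilon(s)\to0$ as $s\to\infty$. Moreover, there is $\vartheta\in(0,1)$ such that
\begin{equation}\label{eq:decay}
 \varepsilon(\vartheta s)\leq\tfrac12\,\varepsilon(s)\quad\text{for all sufficiently large }s.
\end{equation}
\end{proposition}

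\begin{proof}
Let $s_k\to\infty$, and pass to the subsequence and the rescalings $u_k$ of Proposition \ref{prop:limit}. Since $u_0$ is radial, we may compose the maps $T_k$ with rotations and assume that the chosen direction is vertical for every $u_k$. Let $\eta_k,a_k,\omega_k$ be the quantities associated with $u_k$, and write $\{u_0<1\}=B_{r_1}$. Then
\begin{equation}\label{eq:ratio}
 \varepsilon(ts_k)=\frac{a_k(t)}{\omega_k(t)},\qquad\omega_k(t)\to2r_1t^{1/\gamma}.
\end{equation}

A limit of vertical chords of the sets $\{u_k\leq1\}$ is either a vertical chord of $\overline B_{r_1}$ or a point of its equator. Hence $\eta_k\to0$ uniformly on $\{u_k=1\}$, and $\delta_k:=a_k(1)\to0$. Since the sequence was arbitrary, this proves the first assertion.

For the second, we show that if $\delta_k>0$ for all $k$, then along a subsequence
\begin{equation}\label{eq:goal}
 \limsup_{k\to\infty}\frac{\varepsilon(\vartheta s_k)}{\varepsilon(s_k)}\leq C\vartheta^{\,c}\qquad\text{for }0<\vartheta\leq4^{-\gamma}.
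\end{equation}
This suffices. Indeed, fix $\vartheta$ with $C\vartheta^c<1/2$. Along a sequence violating \eqref{eq:decay}, we have $\delta_k>0$ because $a$ is nondecreasing, and \eqref{eq:goal} gives a contradiction.

\medskip
\emph{Step 1. Linearization.}
Let $\ell_k$ attain the minimum in $a_k(1)$. Then $\ell_k\to0$. We replace $u_k(x,y)$ by $u_k(x,y+\ell_k(x))$. This changes neither the equation, nor the limit $u_0$, nor the function $a_k$. By Proposition \ref{prop:max}, we now have
\[
 |\eta_k|\leq\delta_k\quad\text{in }\{m/s_k<u_k\leq1\}.
\]
Set $B^*=B_{r_1}\setminus\{0\}$ and
\[
 w_k(x,y)=\frac{u_k(x,y)-u_k(x,-y)}{\delta_k}.
\]
Since $u_k(x,y)=u_k(x,2\eta_k-y)$, we have $|w_k|\leq2|\partial_yu_0|+o(1)$ on compact subsets of $B^*$.

Both $u_k$ and its mirror image solve $\log\det D^2u=q\log u$. Subtracting the two equations gives a linear elliptic equation for $w_k$. Its coefficients converge smoothly on compact subsets of $B^*$. By Schauder estimates, a subsequence of $w_k$ converges smoothly there to a solution $w$ of
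\[
 \tr\bigl((D^2u_0)^{-1}D^2w\bigr)=\frac{q\,w}{u_0}.
\]
The function $w$ is odd in $y$, and $|w|\leq Cr^{\gamma-1}$, where $r=|z|$. Since $q\gamma=n(\gamma-2)$, the equation reads in polar coordinates
\begin{equation}\label{eq:linear}
 \frac{w_{rr}}{\gamma-1}+\frac{n-1}r\,w_r+\frac{\Delta_{\Sph}w-n(\gamma-2)w}{r^2}=0.
\end{equation}

\medskip
\emph{Step 2. Convergence of the midpoint functions.}
We claim that
\begin{equation}\label{eq:phi}
 \frac{\eta_k}{\delta_k}\to\phi:=-\frac{w}{2\,\partial_yu_0}=-\frac{w/y}{2\gamma c_0r^{\gamma-2}}\quad\text{locally uniformly in }B^*.
\end{equation}
Here $w/y$ is smooth in $B^*$ because $w$ is odd.

Put $b=y-\eta_k(x,y)$, so that $u_k(x,\eta_k+b)=u_k(x,\eta_k-b)$. For $b\neq0$, this identity can be written as
\[
 \frac{w_k(x,b)}b+\frac{\eta_k}{\delta_k}\int_0^1\frac{\partial_yu_k(x,t\eta_k+b)-\partial_yu_k(x,t\eta_k-b)}b\dd t=0.
\]
It extends to $b=0$ by continuity. As $k\to\infty$, the first term tends to $w/y$, and the integral tends to $2\partial_yu_0/y>0$. Both limits are locally uniform. Indeed, where $|y|\geq|x|$, the number $b$ stays away from zero. Where $|y|\leq|x|$, the quotients are averages of $\partial_yw_k$ and of $2\partial_{yy}u_k$ over segments that stay away from the origin. This proves \eqref{eq:phi}.

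Passing to the limit in Proposition \ref{prop:max}, we obtain
\begin{equation}\label{eq:limit-max}
 \min_{\partial B_r}\phi\leq\phi(z)\leq\max_{\partial B_r}\phi\qquad\text{for }0<|z|<r<r_1.
\end{equation}

\medskip
\emph{Step 3. Expansion in spherical harmonics.}
By \eqref{eq:linear}, the coefficient in $w$ of a spherical harmonic of degree $j$ solves an Euler equation in $r$. Its exponents are the roots of
\[
 \frac{\alpha(\alpha-1)}{\gamma-1}+(n-1)\alpha=j(j+n-2)+n(\gamma-2).
\]
For $j=1$, the roots are $\gamma-1$ and $1-n(\gamma-1)$. For $j=2$, they are $\gamma$ and $-n(\gamma-1)$. As $j$ increases further, the larger root $\alpha_j$ increases strictly and the smaller root decreases. In particular,
\[
 \iota:=\alpha_3-\gamma>0.
\]
Since $w$ is bounded, only the exponent $\alpha_j$ occurs when $j\geq2$.

Let $\widetilde w$ be the part of $w$ of degree at least $3$. By orthogonality, $\|\widetilde w(r\,\cdot)\|_{L^2(\Sph)}\leq Cr^{\alpha_3}$ for $r\leq r_1/2$. Equation \eqref{eq:linear} is invariant under dilations, so interior estimates on annuli give
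\[
 |\widetilde w|+r|D\widetilde w|\leq Cr^{\alpha_3}\qquad\text{for }r\leq r_1/3.
\]
As $\widetilde w$ is odd in $y$, it follows that $|\widetilde w/y|\leq Cr^{\alpha_3-1}$ for $r\leq r_1/4$.

The spherical harmonics of degree at most $2$ that are odd in $y$ are spanned by $y/r$ and the functions $x_iy/r^2$. Dividing the expansion of $w$ by $-2\partial_yu_0$, we find constants $c_1,c_2$ and a vector $d\in\R^{n-1}$ such that
\begin{equation}\label{eq:expansion}
 \bigl|\phi-c_1-c_2\,g(r)-d\cdot x\bigr|\leq Cr^{1+\iota}\qquad\text{for }r\leq r_1/4.
\end{equation}
Here $g(r)=r^\tau$ with $\tau=1-(n+1)(\gamma-1)<1$, except that $g(r)=\log r$ if $\tau=0$.

By \eqref{eq:limit-max} and \eqref{eq:expansion}, $c_2\,(g(r)-g(r/2))=O(r)$ as $r\to0$. Since $\tau<1$, this forces $c_2=0$.

\medskip
\emph{Step 4. Conclusion.}
The level sets $\{u_k=\vartheta\}$ converge to the sphere of radius $r_1\vartheta^{1/\gamma}\leq r_1/4$. We use $\ell=\delta_k(c_1+d\cdot x)$ as a competitor in the definition of $a_k(\vartheta)$. By \eqref{eq:phi} and \eqref{eq:expansion},
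\[
 a_k(\vartheta)\leq\delta_k\bigl(C\vartheta^{(1+\iota)/\gamma}+o(1)\bigr).
\]
Together with \eqref{eq:ratio}, this gives \eqref{eq:goal} with $c=\iota/\gamma$.
\end{proof}

We can now finish the proof.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a direction. By Proposition \ref{prop:decay}, for every sufficiently large $s$,
\[
 \varepsilon(s)\leq2^{-j}\varepsilon(\vartheta^{-j}s)\to0\quad\text{as }j\to\infty.
\]
So $a(s)=0$ for all large $s$. By Proposition \ref{prop:max}, the midpoint function is then affine on $\{m<u\leq s\}$ for all large $s$, and hence on $\{u>m\}$. This holds in every direction, and Lemma \ref{lem:ellipsoid} shows that $u$ is ellipsoidal.
\end{proof}

\begin{remark}
On a bounded domain, Proposition \ref{prop:convex} alone gives a symmetry theorem. By \eqref{eq:P}, requiring $P$ to be constant on a smooth boundary amounts to the affine invariant overdetermined condition
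\[
 \kappa\,|Du|^{n+1}=\text{constant}\quad\text{on }\partial\Omega,
\]
which was treated in \cite{BGNT} for $f\equiv1$. The theorem below allows every smooth positive $f$ and assumes no regularity of the boundary. It applies in particular to $f(u)=\lambda|u|^n$, that is, to Monge--Amp\`ere eigenfunctions, which are smooth in the interior by \cite{Le2018}.
\end{remark}

\begin{theorem}[The affine invariant overdetermined problem is solvable only on ellipsoids]\label{thm:serrin}
Let $\Omega\subset\R^n$, $n\geq2$, be a bounded convex domain, and let $f$ be smooth and positive on $(-\infty,0)$. Let $u\in C^\infty(\Omega)\cap C(\overline\Omega)$ be convex and negative in $\Omega$, with
\[
 \det D^2u=f(u)\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega.
\]
Suppose that $U^{ij}u_iu_j$ tends to a finite constant $P_0$ as $\dist(z,\partial\Omega)\to0$. Then $\Omega$ is an ellipsoid and $u$ is ellipsoidal.
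\end{theorem}

\begin{proof}
We apply Section \ref{sec:chords} with $M=0$, in an arbitrary direction. The function $u$ is smooth with $D^2u>0$ near its minimum point, so \eqref{eq:small} holds as in Step 3 of the proof of Lemma \ref{lem:size}. Since $\eta$ is bounded, $J(s)=o(s-m)$ as $s\downarrow m$. By Proposition \ref{prop:convex}, $J$ is convex. It is therefore nonnegative and nondecreasing.

On the other hand, the areas of the convex hypersurfaces $\partial\Omega_s$ are bounded, and \eqref{eq:volume} gives
\[
 J(s)=\int_{\partial\Omega_s}\eta\,(P-P_0)\,\nu_y\dd S\to0\quad\text{as }s\uparrow0.
\]
Hence $J\equiv0$. The conclusion follows from Proposition \ref{prop:convex} and Lemma \ref{lem:ellipsoid}.
\end{proof}

\end{document}
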